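\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Dehn surgery and multiplicities of small dilatations]{Dehn surgery and multiplicities of small dilatation pseudo-Anosovs}
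\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Farb asks whether the pseudo-Anosov mapping class of least dilatation in genus $g$ is unique up to conjugacy. We prove that the number of such conjugacy classes is bounded independently of $g$. The previous bound was polynomial in $g$. More generally, among pseudo-Anosovs of bounded normalized dilatation, only boundedly many have entropy in any rational subspace of $\R$ of a given dimension, and only boundedly many have a given trace field. Our main tool shows that a relation among the entropies of infinitely many fibers is inherited by the cohomology of their parent $3$-manifolds. We also remove Lehmer's conjecture from the hypotheses of a theorem of Leininger, Rafi, Rouse, Shinkle and Verberne on Veech groups. We finish with a second, independent proof of the bound on minimizers.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

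The \emph{dilatation} $\lambda(f)$ of a pseudo-Anosov mapping class $f$ is the factor by which it stretches its unstable foliation, and its \emph{entropy} is $\log\lambda(f)$. For the closed orientable surface $S_g$ of genus $g\geq 2$, pseudo-Anosov conjugacy classes in $\Mod(S_g)$ correspond to closed Teichm\"uller geodesics in the moduli space $\mathcal{M}_g$, and entropy corresponds to length. The least dilatation $\delta_g$ in $\Mod(S_g)$ therefore measures the systole of $\mathcal{M}_g$. Penner showed that $\log\delta_g$ has order $1/g$, and in particular that $\log \delta_g\leq (\log 11)/g$ \cite{Penner}. Much less is known about the classes that attain the minimum. In 2006 Farb asked:

\begin{question}[\cite{Farb}, \S7]\label{farb}
Is there a unique conjugacy class in $\Mod(S_g)$ with dilatation $\delta_g$?
\end{question}

A mapping class has the same dilatation as its inverse and its mirror image, so some bounded ambiguity has to be expected. The underlying problem is whether there is more than that.

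\begin{question}\label{bounded}
Is the number of conjugacy classes in $\Mod(S_g)$ with dilatation $\delta_g$ bounded independently of $g$?
\end{question}

The best bound we know of is due to Leininger and Margalit \cite{LM}, who show that $\mathcal{M}_g$ has at most polynomially many closed geodesics of length at most $L/g$. For large $L$ they also give a polynomial lower bound. So Question \ref{bounded} cannot be answered by counting all geodesics on this scale. One has to understand when two of them have the same length.

We answer Question \ref{bounded} affirmatively. For $P>1$, let $\Psi_P$ be the set of pseudo-Anosov mapping classes $f$ with $\lambda(f)^{|\chi(S)|}\leq P$, where $S$ ranges over \emph{all} connected oriented surfaces of finite type with $\chi(S)<0$. Mapping classes preserve orientation, and we identify two that are conjugate by an orientation-preserving homeomorphism.

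\begin{thm}\label{main}
For each $P>1$ and $m\geq 1$ there is a constant $c(P,m)$ such that, for every $m$-dimensional $\Q$-subspace $\Lambda$ of $\R$, at most $c(P,m)$ elements of $\Psi_P$ have entropy in $\Lambda$.
\end{thm}

Already the case $m=1$ gives the following.

\begin{cor}\label{systole}
The number of conjugacy classes in $\Mod(S_g)$ with dilatation $\delta_g$ is bounded independently of $g$. More generally, the multiplicity of each length at most $L/g$ in the length spectrum of $\mathcal{M}_g$ is bounded in terms of $L$ alone.
\end{cor}

We do not compute the bound, so we do not decide the exact form of Question \ref{farb}.

Our strategy has a parallel in work of Chesebro, DeBlois, Hoffman, Millichap, Mondal and Worden on hidden symmetries of knot complements \cite{CDHMMW}. They use J\o rgensen--Thurston theory to reduce a problem about bounded volume to one about Dehn fillings of a single parent. They then show that a special feature of infinitely many fillings, in their case a cover of a rigid-cusped orbifold, is a restriction of one fixed feature of the parent, where it can be obstructed. For us the parents are supplied by Farb, Leininger and Margalit \cite{FLM}: the mapping tori of $\Psi_P$ are Dehn fillings of finitely many fibered manifolds. The zero set of McMullen's Teichm\"uller polynomial takes the place of the deformation variety. The special feature is a relation among entropies, and what the parents inherit is a linear correspondence between their cohomology groups. Here is an informal version of our main tool, Theorem \ref{technical}.

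\begin{thm}\label{technical_intro}
Fix fibered hyperbolic $3$-manifolds $N_0,\dots,N_m$, and consider tuples consisting of one fibration of each, of bounded normalized dilatation, whose entropies are linearly dependent over $\Q$. With finitely many exceptions, each such tuple satisfies one of finitely many linear correspondences, and each correspondence determines one of the fibrations from the others.
\end{thm}

The proof studies where the Galois conjugates of the dilatations accumulate, using the equidistribution theorem of Yuan and Zhang \cite{YZ}. The device of comparing two descriptions of one limit measure is that of Ullmo and Zhang \cite{Ullmo,Zhang}. Limits with real coefficients occur in work of K\"uhne \cite{Kuhne} and of DeMarco and Mavraki \cite{DM}. Jeon has used unlikely intersections to study a related problem, coincidences among the core lengths of Dehn fillings \cite{Jeon}.

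Section \ref{sec:examples} gives two examples that limit these statements. The dependence on $P$ is necessary, and infinite families of coincidences do occur.

In Section \ref{sec:fields} we turn to the \emph{trace field} $K(f)=\Q(\lambda(f)+\lambda(f)^{-1})\subset\R$. Although it is a much coarser invariant than the dilatation, it too determines an element of $\Psi_P$ up to bounded ambiguity.

\begin{thm}\label{fields}
For each $P>1$ there is a constant $c'(P)$ such that at most $c'(P)$ elements of $\Psi_P$ have any given trace field.
\end{thm}

The trace field also obstructs symmetries of the flat surface preserved by $f$, much as the cusp field obstructs hidden symmetries in \cite{CDHMMW}. These symmetries are recorded by the \emph{Veech group} of $f$, the group of derivatives of affine automorphisms of that surface. Assuming Lehmer's conjecture, Leininger, Rafi, Rouse, Shinkle and Verberne proved that the fibers of a given manifold generically have no parabolic elements in their Veech groups \cite{LRRSV}. A short modification of their argument removes the assumption.

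\begin{thm}\label{veech}
For each $P>1$, only finitely many elements of $\Psi_P$ have totally real trace field. Hence only finitely many have a parabolic element in their Veech group.
\end{thm}

Finally, Section \ref{sec:lacunary} gives a second proof of Corollary \ref{systole}, from a theorem of Bombieri and Zannier on lacunary polynomials. It handles only relations between two entropies, but it applies to entire fibered cones and uses no equidistribution.

\section{Fibered cones and convergent sequences}\label{sec:cones}

\subsection{Fibered cones and Dehn filling}

Let $N$ be an oriented finite-volume hyperbolic $3$-manifold. A basis of $H^1(N;\Z)$ identifies $V=H^1(N;\R)$ with some $\R^b$. We apply $\exp$ coordinatewise, and write $t^\phi=(t^{\phi_1},\dots,t^{\phi_b})$ for $t>0$ and $\phi\in V$. A \emph{fibered cone} of $N$ is the open cone $C$ over an open fibered face $F$ of the unit ball of the Thurston norm $\|\cdot\|$. There are finitely many, and the norm is linear on each. We use the following results of Thurston \cite{Thurston}, Fried \cite{Fried82}, Matsumoto \cite{Matsumoto} and McMullen \cite[\S\S3--5]{McMullen}.

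\begin{fact}\label{cones}
Let $C$ be a fibered cone, over the face $F$.
\begin{enumerate}[label=(\roman*)]
\item Each primitive integral $\phi\in C$ is the class of a fibration. Its fiber is connected with Euler characteristic $-\|\phi\|$, and its monodromy $f_\phi$ is pseudo-Anosov.
\item There is a real-analytic function $\ent\colon C\to(0,\infty)$, homogeneous of degree $-1$, with $\ent(\phi)=\log\lambda(f_\phi)$ for primitive integral $\phi$. On $F$ the function $1/\ent$ is strictly concave and tends to $0$ at the boundary.
\item There is a Laurent polynomial $\Theta$ with integer coefficients such that, for every $\phi\in C$, the number $e^{\ent(\phi)}$ is the largest positive root of $t\mapsto\Theta(t^\phi)$. If $\phi$ is primitive integral, this root is simple.
\end{enumerate}
\end{fact}

Here $\Theta$ is the Teichm\"uller polynomial. The root is simple because, by McMullen's determinant formula, $\Theta(t^\phi)$ divides the characteristic polynomial of a Perron--Frobenius matrix with leading eigenvalue $\lambda(f_\phi)$. When $b=1$ there is only one primitive class in $C$, and we take $\Theta$ to be the minimal polynomial of its dilatation, choosing the basis to lie in $C$.

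Strict concavity and homogeneity together give the obstruction that we will apply to the parent manifolds:
\begin{equation}\label{segment}
\text{the function $\ent$ is not constant on any segment of positive length in $C$.}
\end{equation}
We will also need the arithmetic of dilatations.

\begin{fact}[\cite{Fried85}]\label{perron}
A dilatation $\lambda$ is an algebraic unit, and each of its Galois conjugates $\mu$ satisfies $\lambda^{-1}\leq|\mu|\leq\lambda$.
\end{fact}

For a primitive integral $\phi\in C$, set $\xi(\phi)=\ent(\phi)\,\phi$. This point lies on the hypersurface $\{\ent=1\}$, and it determines $\phi$, which is the primitive class on its ray. The point $\exp\xi(\phi)=\lambda(f_\phi)^\phi$ is algebraic and lies on $\{\Theta=0\}$.

Given a pseudo-Anosov $f$ on $S$, let $f^\circ$ be its restriction to the surface $S^\circ$ obtained by deleting the singularities of its foliations. The mapping torus of $f$ is a Dehn filling of that of $f^\circ$. Farb, Leininger and Margalit proved that, as $f$ ranges over $\Psi_P$, the mapping tori of the maps $f^\circ$ fall into finitely many homeomorphism types \cite[Theorem 1.1]{FLM}. We use this in the following form.

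\begin{prop}\label{reduction}
For each $P>1$ there are a finite list of fibered cones $C$, each in the cohomology of an oriented hyperbolic manifold, and compact sets $K_C\subset\{\xi\in C:\ent(\xi)=1\}$, with the following property. There is a boundedly finite-to-one assignment $f\mapsto(C,\phi)$ on $\Psi_P$, where $\phi\in C$ is primitive integral, $\ent(\phi)=\log\lambda(f)$, and $\xi(\phi)\in K_C$.
\end{prop}

\begin{proof}
List the fibered cones of the finitely many manifolds above, taking each manifold with both orientations. Assign to $f$ a class $\phi$ in one of these cones whose monodromy is $f^\circ$. This class determines $f^\circ$. We recover $f$ by filling in some orbits of punctures, and these orbits correspond to cusps. So if the manifold has $k$ cusps, at most $2^k$ elements of $\Psi_P$ are assigned $\phi$.

By the Euler--Poincar\'e formula, $f$ has at most $2|\chi(S)|$ singularities in $S$. Hence $\|\phi\|\leq3|\chi(S)|$ and $\|\xi(\phi)\|\leq 3\log P$. Set
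\[K_C=\{\xi\in C:\ \ent(\xi)=1,\ \|\xi\|\leq3\log P\}.\]
Radial projection identifies $K_C$ with $\{\eta\in F:\ent(\eta)\leq 3\log P\}$, which is compact by Fact \ref{cones}(ii).
\end{proof}

\subsection{Galois conjugates}

For the rest of this section, fix fibered cones $C_j\subset V_j$ for $0\leq j\leq m$, with polynomials $\Theta_j$, and compact sets $K_j\subset\{\xi\in C_j:\ent(\xi)=1\}$. Identify $V=V_0\oplus\dots\oplus V_m$ with $\R^D$, with its standard inner product. For $y\in\Gm^D(\C)$ write
\[\Log y=(\log|y_1|,\dots,\log|y_D|)\in V.\]

A tuple $\Phi=(\phi_0,\dots,\phi_m)$ of primitive integral classes is \emph{admissible} if $\xi_j=\xi(\phi_j)$ lies in $K_j$ for each $j$. It is \emph{dependent} if in addition the numbers $\ent(\phi_j)$ are linearly dependent over $\Q$. We set
\[\xi(\Phi)=(\xi_0,\dots,\xi_m),\qquad x(\Phi)=\exp\xi(\Phi)\in\Gm^D(\Qbar).\]
Let $E(\Phi)\subset V$ be the real span of the vectors $\Log(\sigma x(\Phi))$, for $\sigma\in\Gal(\Qbar/\Q)$.

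\begin{lem}\label{span}
Let $\Phi$ be admissible, $x=x(\Phi)$, and $\lambda_j=\lambda(f_{\phi_j})$.
\begin{enumerate}[label=(\roman*)]
\item For each $\sigma$ we have $\Log(\sigma x)=(t_0\xi_0,\dots,t_m\xi_m)$, where $t_j=\log|\sigma\lambda_j|/\log\lambda_j\in[-1,1]$.
\item The space $E(\Phi)^\perp$ is spanned by the vectors $b\in\Z^D$ with $x^b=1$, where $x^b=\prod_l x_l^{b_l}$. Every integral vector in $E(\Phi)^\perp$ has this property.
\end{enumerate}
\end{lem}

\begin{proof}
The $j$th block of $x$ is $\lambda_j^{\phi_j}$, so (i) follows from Fact \ref{perron}. The coordinates of $x$ are units in a number field. By Dirichlet's unit theorem their logarithmic embeddings lie in a lattice, so the real linear relations among these embeddings are spanned by the integral ones. An integral vector $b$ is such a relation exactly when $x^b$ is a root of unity. Since $x^b$ is a positive real number, this means $x^b=1$.
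\end{proof}

Now let $Y\subset\Gm^D$ be an irreducible closed subvariety over $\Qbar$ of dimension $r\geq1$. Fix a number field $k\subset\C$, not contained in $\R$, over which $Y$ is defined. A sequence in $Y(\Qbar)$ is \emph{generic} if each proper closed subvariety contains only finitely many of its terms. For an $r$-tuple $B=(b_1,\dots,b_r)$ of vectors in $\R^D$, put
\[g_B(y)=\sum_{j=1}^r|b_j\cdot\Log y|,\qquad \mu_B=(dd^cg_B)^r.\]
The function $g_B$ is continuous and plurisubharmonic, and $\mu_B$ is its Monge--Amp\`ere measure on the smooth locus of $Y(\C)$ \cite{BT}. We need only one local computation. If the functions $w_j=b_j\cdot\log y$ form a holomorphic chart for some branch of the logarithm, then in this chart
\begin{equation}\label{local}
\mu_B\text{ is a fixed positive multiple of Lebesgue measure on }\{\re w=0\}=i\R^r.
\end{equation}

\begin{prop}\label{equi}
Let $\{y_n\}$ be a generic sequence in $Y(\Qbar)$ whose coordinates are algebraic units. Suppose that $\mu_B\neq0$, and that $\max_\sigma g_B(\sigma y_n)\to0$, where $\sigma$ ranges over $\Gal(\Qbar/\Q)$. Then on the smooth locus of $Y(\C)$, the uniform probability measures on the orbits $\Gal(\Qbar/k)\,y_n$ converge weakly to a positive multiple of $\mu_B$.
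\end{prop}

\begin{proof}
We apply the following theorem of Yuan and Zhang \cite[Theorem 5.4.3]{YZ}. Let $\overline L$ be a nef adelic line bundle of positive geometric degree on a quasi-projective variety $Y$ over a number field. If the heights of a generic sequence converge to the height of $Y$, then at each place its Galois orbits equidistribute to the normalized measure $c_1(\overline L)^{\dim Y}$.

For $b\in\Z^D$, pull back $\mathcal{O}([0]+[\infty])$, with its canonical metric, under the map $y\mapsto y^b$ from $\Gm^D$ to $\mathbb{P}^1$ over $\Z$. This gives the trivial bundle on $\Gm^D$, with Green function $|\sum_l b_l\log|y_l|_v|$ at each place $v$. It comes from a nef model on the closure of the graph of the map. Dividing by an integer extends the construction to $b\in\Q^D$.

The Green functions attached to $b$ and $b'$ differ by at most
\[\max_l|b_l-b_l'|\cdot\sum_l\big|\log|y_l|_v\big|,\]
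and the last sum is the Green function of the toric boundary of $(\mathbb{P}^1)^D$. So as rational vectors tend to a given $b\in\R^D$, these bundles converge in the boundary topology of \cite{YZ}. By definition the limit $\overline L_b$ is a nef adelic line bundle. Let $\overline L$ be the restriction of $\sum_j\overline L_{b_j}$ to $Y$. Its Green function at the place $k\subset\C$ is $g_B$, so its measure there is $\mu_B$.

If $B$ is rational, then $\overline L$ is a rational multiple of a pullback of the canonically metrized $\mathcal{O}(2,\dots,2)$ on $(\mathbb{P}^1)^r$. In this case $\overline L^{\,r+1}=0$, and the geometric degree is the mass of $\mu_B$. For real $B$, intersection numbers are by definition limits of those of the approximations, and Monge--Amp\`ere measures converge weakly under locally uniform convergence of potentials \cite{BT}. Thus $\overline L^{\,r+1}=0$, and the geometric degree is at least the mass of $\mu_B$, which is positive. In particular $Y$ has height $0$.

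Since the coordinates of $y_n$ are units, its height is a fixed multiple of the average of $g_B(\sigma y_n)$. This tends to $0$, so the theorem applies.
\end{proof}

\subsection{Passing to the limit}

The next proposition says that along a generic sequence, the multiplicative relations of the individual terms exceed those of the whole sequence by at most $\dim Y$.

\begin{prop}\label{dimension}
Let $\{\Phi_n\}$ be admissible tuples such that the points $x_n=x(\Phi_n)$ form a generic sequence in an irreducible variety $Y$ of dimension $r\geq1$. Suppose that $\xi(\Phi_n)$ converges, and that the spaces $E_n=E(\Phi_n)$ all have dimension $d$ and converge in the Grassmannian. Set $E=\sum_nE_n$. Then $E$ is a rational subspace containing $\Log Y(\C)$, and
\[\dim E\leq d+r.\]
\end{prop}

\begin{proof}
By Lemma \ref{span}(ii), $E$ is rational, and each integral $b\in E^\perp$ satisfies $x_n^b=1$ for all $n$. The $x_n$ are Zariski dense, so $y^b=1$ on $Y$. This gives $\Log Y(\C)\subset E$. For the same reason each $\Theta_j$ vanishes on $Y$.

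Let $\eta=(\eta_0,\dots,\eta_m)=\lim\xi(\Phi_n)$, so that $\eta_j\in K_j$ and $x_\infty=\exp\eta$ lies in $Y(\C)$. Let $E_\infty=\lim E_n$ and $W=E_\infty^\perp$. Lemma \ref{span}(i) shows that
\[\eta\in E_\infty\subset\R\eta_0\oplus\dots\oplus\R\eta_m.\]
It also shows that the vectors $\Log(\sigma x_n)\in E_n$ are uniformly bounded. Hence
\begin{equation}\label{small}
\max_\sigma|b\cdot\Log(\sigma x_n)|\to0\qquad\text{for every }b\in W.
\end{equation}
Near $x_\infty$ use the branch of $\log$ with $\log x_\infty=\eta$. For $b\in W$ let $u_b=b\cdot\log y$, a holomorphic function on $Y$ near $x_\infty$ that vanishes at $x_\infty$.

\smallskip
\emph{Step 1: choosing coordinates.} Suppose that $y\in Y(\C)$ is near $x_\infty$ and that every $u_b$ vanishes at $y$. Then $\log y\in E_\infty\otimes\C$, so $\log y=(z_0\eta_0,\dots,z_m\eta_m)$ with each $z_j$ near $1$. The number $z_j$ is a zero of the entire function $z\mapsto\Theta_j(\exp(z\eta_j))$, which is not identically zero by Fact \ref{cones}(iii). So $z_j=1$, and $x_\infty$ is an isolated common zero of the $u_b$.

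It follows that on any positive-dimensional irreducible analytic germ in $Y$ at $x_\infty$, the $b$ for which $u_b$ vanishes identically form a proper subspace of $W$. We can therefore choose $b_1,\dots,b_r\in W$ in turn, each lowering the dimension of the germ of the common zero set by one. Then $w=(u_{b_1},\dots,u_{b_r})$ is a finite open map from a neighborhood of $x_\infty$ in $Y(\C)$ to a neighborhood of $0$ in $\C^r$.

The images of the singular points of $Y$ and of the critical points of $w$ lie in a proper analytic subset, which cannot contain an open piece of $i\R^r$. So there is a smooth point $y_0$, with $\re w(y_0)=0$, at which $w$ is a chart. Write $Z$ for a small connected neighborhood of $y_0$ in $\{\re w=0\}$, and put $B=(b_1,\dots,b_r)$. By \eqref{local}, $\mu_B\neq0$. By \eqref{small} and Proposition \ref{equi}, the Galois orbits of the $x_n$ converge to a positive multiple of $\mu_B$.

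\smallskip
\emph{Step 2: comparing measures.} Fix $b\in W$ and regard $u=u_b$ as a function of $w$ near $y_0$. Each point of $Z$ is a limit of Galois conjugates of the $x_n$. So \eqref{small} gives $\re u=0$ on $Z$, and in particular $\partial u/\partial w_j$ is real on $Z$.

Fix $j$ and a small real $t\neq0$, and let $B'$ be obtained from $B$ by replacing $b_j$ with $b_j+tb$. The corresponding map $w'$ is also a chart at $y_0$. The $r$-dimensional manifold $\{\re w'=0\}$ contains $Z$, so the two agree near $y_0$. Changing variables from $\im w'$ to $\im w$ in \eqref{local} gives
\[\mu_{B'}=\Big|1+t\,\frac{\partial u}{\partial w_j}\Big|\,\mu_B\qquad\text{near }y_0.\]
Proposition \ref{equi} applies to $B'$ as well, with the same sequence. Hence $\mu_{B'}$ is a constant multiple of $\mu_B$, and $\partial u/\partial w_j$ equals a real constant $c_j$ on $Z$ near $y_0$. A holomorphic function is determined by its values on an open piece of $i\R^r$, so $du=\sum_jc_j\,dw_j$ near $y_0$.

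Set $b'=b-\sum_jc_jb_j\in W$. The rational $1$-form $\sum_lb_l'\,dy_l/y_l$ vanishes on an open subset of $Y(\C)$, and hence on all of $Y$.

\smallskip
\emph{Step 3: the relation holds exactly.} Taking residues on a smooth projective model of $Y$ gives $\sum_lb_l'\ord_\Delta(y_l)=0$ for every prime divisor $\Delta$. These linear conditions have integer coefficients, so $b'$ is a real combination of integral vectors $a$ that also satisfy them. For such an $a$, the function $y^a$ has no zeros or poles and is therefore constant on $Y$.

Consequently, for each fixed $\sigma$, the number $b'\cdot\Log(\sigma x_n)$ does not depend on $n$. It tends to $0$ by \eqref{small}, so it is $0$. Thus $b'\in E^\perp$.

We have shown that $W\subset E^\perp+\R b_1+\dots+\R b_r$. Comparing dimensions gives $D-d\leq D-\dim E+r$.
\end{proof}

We can now state and prove the precise form of Theorem \ref{technical_intro}.

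\begin{thm}\label{technical}
There is a finite collection $\mathcal{E}$ of rational subspaces of $V$ such that:
\begin{enumerate}[label=(\roman*)]
\item for all but finitely many dependent tuples $\Phi$, the point $\xi(\Phi)$ lies in some $E\in\mathcal{E}$; and
\item for each $E\in\mathcal{E}$ there is an index $i$ with $E\cap V_i=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Consider the Zariski closure of $\{x(\Phi):\Phi\text{ dependent}\}$. Since $x(\Phi)$ determines $\Phi$, its zero-dimensional components account for finitely many tuples. For each component $Y$ of dimension $r\geq1$, we will find a rational subspace $E$ that contains $\Log Y(\C)$ and satisfies (ii). As $\Log x(\Phi)=\xi(\Phi)$, this will prove the theorem.

The points $x(\Phi)$ in $Y$ are Zariski dense in it, and $Y$ has only countably many subvarieties over $\Qbar$. So there are dependent tuples $\Phi_n$ whose points form a generic sequence in $Y$. Pass to a subsequence to which Proposition \ref{dimension} applies, and let $E$ be the subspace it provides. We may also assume that there is a fixed index $i$ such that each $\Phi_n$ satisfies an integral relation among its entropies whose $i$th coefficient is nonzero.

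Fix $n$ so that $x_n$ is a smooth point of $Y$, and write $\xi=\xi(\Phi_n)=(\xi_0,\dots,\xi_m)$. The variety $Y$ is defined over $\R$ because it has a Zariski dense set of real points. So the logarithm of a small neighborhood of $x_n$ in $Y(\R)$ is an $r$-dimensional submanifold $\mathcal{Y}\subset E$ through $\xi$. Define
\[\omega\colon C_0\times\dots\times C_m\to\R^{m+1},\qquad \omega(\zeta_0,\dots,\zeta_m)=\big(1/\ent(\zeta_0),\dots,1/\ent(\zeta_m)\big).\]
By the simplicity of the root in Fact \ref{cones}(iii), $\Theta_j\circ\exp$ has nonzero radial derivative at $\xi_j$. Its real zero set near $\xi_j$ is therefore a smooth hypersurface. This contains the hypersurface $\{\ent=1\}$, so the two agree near $\xi_j$. After shrinking $\mathcal{Y}$, we conclude that $\omega$ is constant on $\mathcal{Y}$.

Since $\omega$ is homogeneous of degree one in each block,
\[d\omega_\xi(t_0\xi_0,\dots,t_m\xi_m)=(t_0,\dots,t_m).\]
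By Lemma \ref{span}(i), $d\omega_\xi$ is thus injective on $E_n$. Let $\lambda_j$ be the dilatations of $\Phi_n$, and let $\prod_j\lambda_j^{a_j}=1$ be its relation, with $a_i\neq0$. Every Galois conjugate satisfies the same relation, so
\[d\omega_\xi(E_n)\subset\Big\{t\in\R^{m+1}:\ \sum_ja_j(\log\lambda_j)\,t_j=0\Big\}.\]
In particular $d\omega_\xi(E_n)$ does not contain the $i$th standard basis vector $e_i$. These are open conditions. Shrinking $\mathcal{Y}$ again, we may assume for every $\zeta\in\mathcal{Y}$ that $d\omega_\zeta$ is injective on $E_n$ and that $e_i\notin d\omega_\zeta(E_n)$.

Now $T_\zeta\mathcal{Y}\subset\ker d\omega_\zeta$, so $T_\zeta\mathcal{Y}\cap E_n=0$. Proposition \ref{dimension} says that $\dim E\leq r+\dim E_n$, and therefore
\[E=T_\zeta\mathcal{Y}\oplus E_n\qquad\text{for every }\zeta\in\mathcal{Y}.\]
Let $v\in E\cap V_i$, and write $v=v'+v''$ according to this decomposition. Then $d\omega_\zeta(v'')=d\omega_\zeta(v)$ is a multiple of $e_i$, which forces $v''=0$. So $v$ is tangent to $\mathcal{Y}$ at every point, and $\xi+sv\in\mathcal{Y}$ for all small $s$. This makes $\ent(\xi_i+sv)$ constant, and \eqref{segment} gives $v=0$.
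\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{technical} to each $(m+1)$-tuple of cones from Proposition \ref{reduction}, allowing repetition, with the compact sets given there. Let $J$ be the total number of subspaces and exceptional tuples that arise. It depends only on $P$ and $m$.

Let $A$ be a finite nonempty set of pairs $(C,\phi)$ assigned to elements of $\Psi_P$ with entropy in $\Lambda$. Since $\dim_\Q\Lambda=m$, every element of $A^{m+1}$ is a dependent tuple. If $E\cap V_i=0$ and $\xi(\Phi)\in E$, then $\xi(\phi_i)$, and hence $\phi_i$, is determined by the other entries of $\Phi$. So each subspace accounts for at most $|A|^m$ elements of $A^{m+1}$, as does each exceptional tuple. Thus $|A|^{m+1}\leq J|A|^m$, and $|A|\leq J$. The assignment of Proposition \ref{reduction} is boundedly finite-to-one, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{systole}]
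If $f\in\Mod(S_g)$ has entropy at most $L/g$, then $\lambda(f)^{2g-2}\leq e^{2L}$. Apply Theorem \ref{main} with $P=e^{2L}$ and $m=1$. By Penner's bound, $L=\log11$ covers the classes of least dilatation.
\end{proof}

\section{Two cautionary examples}\label{sec:examples}

Both examples come from covering spaces. The first shows that the constant in Theorem \ref{main} must depend on $P$.

\begin{example}\label{ex:lifts}
Let $f$ be a pseudo-Anosov on a closed surface $S$. For each $j\geq2$, the kernel of $\pi_1(S)\to H_1(S;\Z/j\Z)$ is characteristic, so $f$ lifts to the corresponding cover. The lifts are pseudo-Anosovs on surfaces of different genera, and all have dilatation $\lambda(f)$. Hence $c(P,1)\to\infty$ as $P\to\infty$.
\end{example}

The second shows that the subspaces in Theorem \ref{technical} cannot be dispensed with.

\begin{example}\label{ex:covers}
Let $C$ be a fibered cone of a manifold $N$ with $b_1(N)\geq2$, and let $p\colon N'\to N$ be a cover of degree $n$. Then $p^*C$ lies in a fibered cone of $N'$. If $\phi\in C$ is primitive integral, then $p^*\phi=j\phi'$ with $\phi'$ primitive and $j$ dividing $n$. The monodromy of $\phi'$ is a lift of $f_\phi^{\,j}$, so
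\[\ent(\phi')=j\ent(\phi),\qquad \xi(\phi')=p^*\xi(\phi).\]
Letting $\xi(\phi)$ range over a compact neighborhood in $\{\ent=1\}$ gives infinitely many dependent pairs $(\phi,\phi')$. The subspace that accounts for them is the graph of $p^*$.
\end{example}

In Example \ref{ex:covers} the coincidences are restrictions of a single cover of the parent, just as in \cite{CDHMMW}. We do not claim that every subspace in Theorem \ref{technical} comes from a cover.

\section{Trace fields}\label{sec:fields}

We write $h(\alpha)$ for the absolute logarithmic height of an algebraic number $\alpha$ and $M(\alpha)$ for its Mahler measure, so that $\log M(\alpha)=h(\alpha)\deg\alpha$. Throughout this section $P$ is fixed, and constants may depend on it.

\subsection{Pseudo-Anosovs with a common trace field}

Let $f\in\Psi_P$ be assigned $(C,\phi)$ by Proposition \ref{reduction}. Then $\lambda(f)$ is a root of the nonzero integral Laurent polynomial $\Theta(t^\phi)$. The Mahler measure of a polynomial is at most the sum of the absolute values of its coefficients, and only finitely many $\Theta$ occur. So there is a constant $c_1$ with
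\begin{equation}\label{height}
h(\lambda(f))\leq \frac{c_1}{[K(f):\Q]}\qquad\text{for all }f\in\Psi_P.
\end{equation}
We compare this with a theorem of Amoroso and David \cite[Th\'eor\`eme 1.6]{AD}. It gives absolute constants $c_2,\kappa>0$ such that multiplicatively independent algebraic numbers $\alpha$ and $\beta$, lying in a field of degree at most $n$, satisfy
\[h(\alpha)h(\beta)\geq c_2\,n^{-1}(\log3n)^{-\kappa}.\]

\begin{proof}[Proof of Theorem \ref{fields}]
Suppose that $f,f'\in\Psi_P$ have the same trace field, of degree $d$. Their dilatations generate a field of degree at most $4d$. If they are multiplicatively independent, then \eqref{height} gives
\[c_1^2\,d^{-2}\geq c_2\,(4d)^{-1}(\log12d)^{-\kappa},\]
so $d$ is at most a constant $d_0$.

Thus for a field $K$ of degree greater than $d_0$, the entropies of all elements of $\Psi_P$ with trace field $K$ lie in one $\Q$-line. By Theorem \ref{main} there are at most $c(P,1)$ such elements. On the other hand, \eqref{height} and Northcott's theorem show that only finitely many numbers occur as dilatations of elements of $\Psi_P$ with trace field of degree at most $d_0$. Each occurs at most $c(P,1)$ times.
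\end{proof}

\subsection{Veech groups without parabolics}

The idea of bounding the number of real roots of $\Theta(t^\phi)$ is taken from \cite{LRRSV}. The only new point below is that Dobrowolski's theorem can replace Lehmer's conjecture. That theorem gives an absolute constant $c_3>0$ such that
\[\log M(\alpha)\geq c_3(\log 3n)^{-3}\]
for every nonzero algebraic integer $\alpha$ of degree at most $n$ that is not a root of unity \cite{Dobrowolski}.

\begin{proof}[Proof of Theorem \ref{veech}]
Let $f\in\Psi_P$ be assigned $(C,\phi)$, and put $\lambda=\lambda(f)$. Suppose that $K(f)$ is totally real. Then each conjugate of $\lambda$ is real or has absolute value $1$. The Laurent polynomial $\Theta(t^\phi)$ has boundedly many terms, so by Descartes' rule of signs it has at most a constant number $R$ of nonzero real roots. Using Fact \ref{perron} and the bound $\|\xi(\phi)\|\leq3\log P$, we get
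\[\log M(\lambda)\leq R\log\lambda\leq\frac{3R\log P}{\|\phi\|}.\]
The exponents of $\Theta(t^\phi)$ are linear functions of $\phi$, so $\deg\lambda\leq c_4\|\phi\|$ for a constant $c_4$. Therefore
\[c_3\big(\log(3c_4\|\phi\|)\big)^{-3}\leq\frac{3R\log P}{\|\phi\|}.\]
This bounds $\|\phi\|$, leaving finitely many possibilities for $\phi$ and hence for $f$.

For the second assertion, Hubert and Lanneau show that if the Veech group of a translation surface contains both hyperbolic and parabolic elements, then its trace field is totally real \cite{HL}. Apply this to the flat surface of $f$, passing to the orientation double cover if necessary. The trace field of the Veech group contains $K(f)$, so $K(f)$ is totally real.
\end{proof}

The function $\ent$ is bounded on compact subsets of an open fibered face. So such a subset contains the projections of only finitely many fibrations with a parabolic in their Veech group. This is the conclusion obtained conditionally in \cite{LRRSV}.

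\subsection{Questions}

The proof of Theorem \ref{technical} passes to a Zariski closure and gives no estimate for the number of its components. This suggests two problems.

\begin{question}
What is the least bound in Corollary \ref{systole} for minimizers of large genus? For fixed $P$, can $c(P,m)$ be taken linear in $m$?
\end{question}

\begin{question}
Apart from finitely many exceptions for each $P$ and $m$, does every linearly dependent set of $m+1$ entropies from $\Psi_P$ contain two with rational ratio?
\end{question}

\section{The lacunary polynomial approach}\label{sec:lacunary}

We now reprove the case $m=1$ of Theorem \ref{main}, which is all that Corollary \ref{systole} and Theorem \ref{fields} require. This proof needs no compactness hypothesis, and it shows that the inherited correspondences preserve entropy. Entropy-preserving correspondences between different manifolds were observed, among fillings of the magic manifold, by Kin, Kojima and Takasawa \cite{KKT}. Theorem \ref{pairs} says that finitely many such correspondences, defined on subspaces, explain all coincidences between two cones.

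We use the following theorem, conjectured by Schinzel and proved by Bombieri and Zannier \cite{BZ}; see also \cite[Theorem 1.6]{BMZ}.

\begin{thm}[Bombieri--Zannier]\label{BZ}
Let $A_0$ and $A_1$ be coprime Laurent polynomials over $\Q$ in $n$ variables. There is a finite set of nonzero vectors in $\Z^n$ with the following property. If $a\in\Z^n$ and $\zeta\in\C^*$ is not a root of unity, and $A_0(\zeta^a)=A_1(\zeta^a)=0$, then $a$ is orthogonal to a vector in this set.
\end{thm}

Fix fibered cones $C_0\subset V_0$ and $C_1\subset V_1$. For $a=(a_0,a_1)\in C_0\times C_1$ write $\ent_j(a)=\ent(a_j)$. Call $a$ a \emph{coincidence} if it is integral, not necessarily primitive, and $\ent_0(a)=\ent_1(a)$. Call a rational subspace $E\subset V_0\oplus V_1$ \emph{isentropic} if it meets $C_0\times C_1$ and $\ent_0=\ent_1$ throughout the intersection.

\begin{thm}\label{pairs}
The coincidences are contained in finitely many isentropic subspaces. Each isentropic subspace projects injectively to $V_0$ and to $V_1$.
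\end{thm}

\begin{proof}
We show by induction on $n=\dim E$ that the coincidences in any rational subspace $E$ lie in finitely many isentropic subspaces. There is nothing to prove unless the open convex set $U=E\cap(C_0\times C_1)$ is nonempty.

Identify the integral points of $E$ with $\Z^n$. Then $\Theta_j$ pulls back to a Laurent polynomial $A_j$ in $n$ variables, with $A_j(t^a)=\Theta_j(t^{a_j})$. By Fact \ref{cones}(iii), $A_j$ is nonzero and
\[A_j\big(\exp(\ent_j(a)\,a)\big)=0\qquad\text{for all }a\in U.\]
The set $U$ is connected and $\ent_j$ is real-analytic. Hence some factor $A_j^*$ of $A_j$, irreducible over $\Q$, satisfies the same identity.

Suppose first that $A_0^*$ and $A_1^*$ are coprime. If $a\in U$ is a coincidence and $\zeta=e^{\ent_0(a)}>1$, then both polynomials vanish at $\zeta^a$. By Theorem \ref{BZ}, $a$ lies in one of finitely many rational hyperplanes of $E$, and the inductive hypothesis applies to these.

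Otherwise $A_0^*$ and $A_1^*$ agree up to a unit. Then for every $a\in U$, the number $e^{\ent_1(a)}$ is a root of $\Theta_0(t^{a_0})$. The largest root is $e^{\ent_0(a)}$, so $\ent_1\leq\ent_0$ on $U$. By symmetry equality holds, and $E$ is itself isentropic.

Finally, suppose that an isentropic $E$ contains $(0,v)$, and take $a\in E\cap(C_0\times C_1)$. Then $\ent(a_1+sv)=\ent(a_0)$ for all small $s$, so $v=0$ by \eqref{segment}. The other projection is treated in the same way.
\end{proof}

\begin{cor}\label{wholecone}
Given finitely many fibered cones, there is a bound on the number of primitive integral classes in them whose entropies are rational multiples of any one real number.
\end{cor}

\begin{proof}
Fix one such class $\phi$. If $\phi'$ is another, then $\ent(\phi')=(p/q)\ent(\phi)$ for some positive integers $p$ and $q$. So $(q\phi,p\phi')$ is a coincidence. It lies in one of the finitely many isentropic subspaces that Theorem \ref{pairs} provides for the given cones. That subspace is the graph of a linear map, so together with $\phi$ it determines the ray through $\phi'$, and hence $\phi'$.
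\end{proof}

\begin{proof}[Second proof of Corollary \ref{systole}]
Apply Corollary \ref{wholecone} to the cones of Proposition \ref{reduction}, with $P=e^{2L}$. This bounds the number of elements of $\Psi_P$ with any given entropy. The set $\Psi_P$ contains every pseudo-Anosov class in $\Mod(S_g)$ of entropy at most $L/g$, and for $L=\log 11$ these include the minimizers.
\end{proof}

\end{document}
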